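\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\fk}{\mathfrak}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\CS}{\mathcal S}
\newcommand{\CM}{\mathcal M}
\newcommand{\CD}{\mathcal D}
\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CR}{\mathcal R}
\newcommand{\Zg}{\mathcal Z(\fk g)}
\newcommand{\U}{\mathrm U}
\newcommand{\Smod}{\mathcal Smod}
\newcommand{\CJ}{\mathrm{CJ}^{\infty}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
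\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Stabilization for real reductive groups]{Stabilization, Bernstein--Zelevinsky Filtrations and Second Adjointness for Real Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Archimedean analogue of Bernstein's stabilization theorem. If $\pi$ is any smooth Fr\'echet representation of moderate growth of a real reductive group and $\fk n$ is the nilradical of a parabolic subalgebra, then $\bigcap_k\fk n^k\pi$ is closed. The same holds for every degenerate Whittaker character. No admissibility is assumed. We deduce that the twisted smooth Casselman--Jacquet functors are exact and preserve homology on the whole smooth category, that a canonical Bernstein--Zelevinsky filtration exists for every group and every parabolic subgroup, and that second adjointness holds beyond admissible representations.
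\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{}
Let $G$ be a real reductive group, $P=LN$ a parabolic subgroup, and $\Smod_G$ the category of smooth Fr\'echet representations of moderate growth. Over a $p$-adic field, three theorems govern restriction to $P$. The Jacquet functor and its twists are exact; the restriction is filtered by the spectrum of $N$ \cite{BZ}; and the Jacquet functor is right adjoint to induction from the opposite parabolic \cite{Be}. All three hold for arbitrary smooth representations. This generality matters, since restrictions from larger groups and spaces of functions are seldom admissible.

Over $\BR$, the role of the Jacquet functor is taken by the smooth Casselman--Jacquet functor
\[
\CJ_N(\pi)=\varprojlim_k\pi/\ov{\fk n^k\pi}.
\]
Chan--Wu--Yu--Zhang \cite{CWYZ} developed its basic properties and proved its exactness on Casselman--Wallach representations. For these representations and abelian $N$, Wu--Yu \cite{WY} constructed the spectral filtration and showed that $\CJ_N$ preserves $\fk n$-homology. They assume that principal series have a ``coarse spectral filtration'', which is available for general linear groups and in some orthogonal cases. Xiao--Yu \cite{XY} removed this assumption from the homological statement and thereby proved Casselman's comparison conjecture; they report a different proof by H.~Xue. These arguments depend on finite length.

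We prove versions of the three theorems for all of $\Smod_G$. They follow from one closedness statement. A \emph{Whittaker pair} $(S,f)$ consists of $S,f\in\fk g$ such that $\ad S$ is diagonalizable over $\BR$ and $[S,f]=-2f$. It determines a unipotent group and a character of it,
\[
V_S=\exp\fk g^S_{\ge2},\qquad\psi_f(\exp X)=e^{i\langle f,X\rangle}.
\]
Every unitary character of the unipotent radical of a parabolic subgroup arises in this way. For a unitary character $\psi$ of a unipotent group $V$, let $I_\psi\subset\U(\fk v)$ be the kernel of $d\psi$, and put
\[
J_{V,\psi}\pi=\bigcap_kI_\psi^k\pi,\qquad\CJ_{V,\psi}(\pi)=\varprojlim_k\pi/\ov{I_\psi^k\pi}.
\]
No closure is taken in the first definition. A trivial $\psi$ is omitted.

\begin{theorem}[Stabilization]\label{main}
For every $\pi\in\Smod_G$ and every Whittaker pair $(S,f)$, the subspace $J_{V_S,\psi_f}\pi$ is closed in $\pi$. In particular, $\bigcap_k\fk n^k\pi$ is closed.
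\end{theorem}

To explain the name, let $a_t$ be a central one-parameter subgroup of $L$ contracting $N$. The last assertion is equivalent to the following estimate. For every $\varphi\in C_c^\infty(G)$, every continuous seminorm $p$ and every $k$, there is a continuous seminorm $q$ with
\begin{equation}\label{stab}
p(\varphi\,a_tv)\le e^{-kt}q(v)\qquad(v\in J_N\pi,\ t\ge0).
\end{equation}
In the $p$-adic case, a $K$-fixed vector $v$ that dies in the Jacquet module satisfies $e_Ka^mv=0$ for large $m$, and Bernstein's stabilization theorem bounds $m$ independently of $v$. Estimate \eqref{stab} is the corresponding uniformity.

The action of all of $G$ is essential: the statement fails for representations of the mirabolic subgroup of $\GL_2(\BR)$ \cite[\S3.6]{WY}. We do not assert that the individual subspaces $I_\psi^k\pi$ are closed.

\subsection{Spectral reduction}
\begin{theorem}\label{reduction}
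Let $(V,\psi)=(V_S,\psi_f)$ for a Whittaker pair $(S,f)$. Then $\CJ_{V,\psi}(\pi)=\pi/J_{V,\psi}\pi$, and the functor $\CJ_{V,\psi}$ is exact on $\Smod_G$. For all $\pi\in\Smod_G$ and all $i$, the natural map
\[
\mathrm H_i(\fk v,\pi\otimes\psi^{-1})\longrightarrow\mathrm H_i(\fk v,\CJ_{V,\psi}(\pi)\otimes\psi^{-1})
\]
is a topological isomorphism.
\end{theorem}
By \cite[Theorem 1.3]{WY}, the comparison theorem of \cite{XY} is the case where $\pi$ is Casselman--Wallach, $V=N$ and $\psi=1$.

\subsection{Spectral decomposition}
Let $\fk g=\bigoplus_{j\in\mathbb Z}\fk g_j$ be the grading attached to $P$, so that $\fk l=\fk g_0$ and $\fk g_1$ generates $\fk n$. Each $\xi\in\fk g_{-j}$, $j\ge1$, defines a character $\psi_\xi$ of $N_j=\exp\fk g_{\ge j}$; write $J_\xi=J_{N_j,\psi_\xi}$. Let $\CO_0=\{0\}\subset\fk g_{-1}$. Let $\CO_1,\dots,\CO_{r-1}$ be the finitely many non-zero $L$-orbits in the spaces $\fk g_{-j}$, ordered first by increasing $j$ and then by increasing dimension. Put
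\[
\pi_\ell=\bigcap_{i<\ell}\ \bigcap_{\xi\in\CO_i}J_\xi\pi .
\]

\begin{theorem}\label{BZ}
For every parabolic subgroup $P$ and every $\pi\in\Smod_G$,
\[
\pi=\pi_0\supset\pi_1\supset\dots\supset\pi_r=0
\]
is a functorial filtration by closed $(\fk g,P)$-submodules. Moreover:
\begin{enumerate}
\item $\pi_0/\pi_1\simeq\CJ_N(\pi)$. For $\xi\in\CO_\ell\subset\fk g_{-j}$, the quotient $\pi_\ell/\pi_{\ell+1}$ injects into the unnormalized smooth induction of $\CJ_{N_j,\psi_\xi}(\pi)$ from the stabilizer $P_\xi$ of $\psi_\xi$ to $P$.
\item If $N$ is abelian, then $\pi_\ell=\CS(\widehat N\setminus Z_\ell)\cdot\pi$, where $Z_\ell=\bigcup_{i<\ell}\CO_i$. If in addition $\pi$ is nuclear and $\CO_\ell$ is open, then $\pi_\ell/\pi_{\ell+1}$ is the Schwartz induction from $P_\xi$ of the twisted Jacquet module of $\pi$ at $\psi_\xi$.
\end{enumerate}
\end{theorem}
In particular, \cite[Theorem 1.6]{WY} holds unconditionally.

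Now let $\GL_n$ be taken over $\BR$ or $\BC$, let $M_n$ be the mirabolic subgroup and $V_n$ its unipotent radical. As in \cite[\S3.2]{WY}, let $\Psi$ be the normalized twisted Jacquet functor from $M_m$ to $M_{m-1}$, and $I$ the Schwartz induction in the other direction. Put $D^{k+1}=\CJ_{V_{n-k}}\circ\Psi^k$.

\begin{theorem}\label{GL}
The functors $D^{k+1}$ are exact on $\Smod_{\GL_n}$. For every $\pi\in\Smod_{\GL_n}$, the restriction $\pi|_{M_n}$ has a decreasing filtration by closed subrepresentations with successive quotients $I^k(D^{k+1}\pi)$, $0\le k\le n-1$.
\end{theorem}
For Casselman--Wallach representations this is proved in \cite{WY}. For general representations of $M_n$, the filtration of \cite{CWYZ} involves closures of the induced pieces. Theorem \ref{GL} shows that these closures are unnecessary for restrictions from $\GL_n$.

\subsection{Application to second adjointness}
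Let $H\in[\fk g,\fk g]$ be the element defining the grading, and let $\ov P=L\ov N$ be the opposite parabolic subgroup.

\begin{theorem}\label{adjoint}
Let $\sigma\in\Smod_L$. Suppose that for some $r$ the operators $e^{-rt}\sigma(\exp tH)$, $t\ge0$, are equicontinuous. Then for every $\pi\in\Smod_G$ there is a natural isomorphism
\[
\Hom_G\big(\Ind_{\ov P}^G\sigma,\ \pi\big)\simeq\Hom_L\big(\sigma,\ \delta_P^{-1/2}\otimes\CJ_N(\pi)^{\ov{\fk n}}\big).
\]
\end{theorem}
Since $\exp tH$ is central in $L$, the hypothesis holds for the smooth vectors of any Banach representation of $L$. When $\sigma$ and $\pi$ both have finite length, the theorem amounts to the non-degeneracy of Casselman's pairing, due to Mili\v ci\'c and Hecht--Schmid; see Yom Din \cite{YD}. Without admissibility, the closest earlier result is the tempered second adjoint theorem of Crisp--Higson for $\mathrm{SL}_2(\BR)$ \cite{CH}.

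\subsection{Method}
As in the work of Harish-Chandra and Casselman--Osborne \cite{CO}, the function $t\mapsto\varphi a_tv$ nearly satisfies an ordinary differential equation with coefficients in the center $\Zg$. Without admissibility these coefficients are unbounded operators, and the real parts of the characteristic roots may fill the whole line. Thus there is no spectral gap to use.

In Section \ref{sec-res} we show that the characteristic polynomial can still be inverted on any vertical line, up to an explicit factor in $\Zg$, and that these factors have no common zero as the line varies. Induction on the dimension of a subvariety of $\operatorname{Spec}\Zg[s]$ then gives \eqref{stab}. Our use of finite-dimensional tensor factors to control exponential weights is in the spirit of the multiplier theorems of Delorme and of \cite{BLZZ}. For unitary representations of $\mathrm{SL}_2(\BR)$, related estimates are due to Flaminio--Forni \cite{FF}. To reach non-trivial characters we use root exchange and the deformation of Whittaker pairs from \cite{GGS,GGKPS}.

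\subsection{Notation and conventions}
\begin{itemize}
\item A real reductive group is a reductive almost linear Nash group. Gothic letters denote real Lie algebras, except for the Cartan subalgebra $\fk h$ below, and $\U(\cdot)$ is the complex enveloping algebra. We fix a non-degenerate invariant form $\langle\,,\rangle$ on $\fk g$. The $j$-eigenspace of $\ad S$ is $\fk g^S_j$.
\item $L=Z_G(H)$, $a_t=\exp(-tH)$ and $\delta_P(l)=|\det\Ad(l)|_{\fk n}|$. The functor $\Ind$ is normalized smooth induction.
\item $\CD(G)$ is the space of smooth compactly supported measures on $G$. On a unipotent group we identify functions with measures by a Haar measure.
\item $\|\cdot\|$ is a submultiplicative algebraic norm on $G$; for semisimple $G$ we take the operator norm of $\Ad(g)$. Seminorms are continuous. A seminorm $p$ has \emph{growth $R$} if $p(gv)\le\|g\|^Rp(v)$. Such seminorms define the topology of $\pi$, and the letter $p$ always denotes one of them. We put $p_m(v)=\sum_up(uv)$, where $u$ runs over the monomials of degree $\le m$ in a basis of $\fk g$.
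\item $O(T^{-\infty})$ means $O(T^{-k})$ in every seminorm and for every $k$; similarly for $O(e^{-\infty t})$. Exactness means exactness as vector spaces. Nuclearity is not assumed.
\end{itemize}

\section{Preliminary}
In this section $V$ is a unipotent Nash group, $\psi$ is a unitary character of $V$, and $\pi\in\Smod_V$. We assume that $\fk v=\bigoplus\fk v_j$ is graded by real numbers $j\ge1$, and let $d_T$ be the automorphism acting by $T^j$ on $\fk v_j$. Vectors in $J\pi=J_{V,\psi}\pi$ are called \emph{flat}. If $V\subset G$ and $\pi\in\Smod_G$, then $J\pi$ is $\fk g$-stable. Indeed, $\fk v$ acts nilpotently on $\fk g$, so $\fk gI_\psi^{k+c}\subset I_\psi^k\U(\fk g)$ for a constant $c$.

\subsection{Mollifiers}
Let $\CM$ be the convolution algebra of measures $\mu$ on $V$ such that $\|\mu\|_R=\int(1+|\log n|)^R\,d|\mu|$ is finite for all $R$. It acts on $\pi$. Let $\CM_0$ be the ideal of measures annihilating all polynomials. A \emph{mollifier} is a function $\chi\in\CS(V)$ with $\chi-\delta_e\in\CM_0$. Any $\chi$ whose Fourier transform on $\fk v$ equals $1$ near $0$ is one. We fix a mollifier $\chi$.

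For $\theta\in\CM$ and $T\ge1$, let $\theta_T$ be the push-forward of $\theta$ by $d_T$, and let $\theta^\psi_T=\psi^{-1}\theta_T$. For $\theta\in\CS(V)$ we have
\begin{equation}\label{deriv}
\theta_T^\psi*(X-d\psi(X))=T^{-j}(\theta*X)_T^\psi\qquad(X\in\fk v_j).
\end{equation}
Integrating Taylor's formula for $s\mapsto\delta_{\exp sX}$ against $\mu\in\CM_0$ gives, for every $m$,
\begin{equation}\label{taylor}
\mu=\sum_\alpha X_\alpha*\mu_\alpha .
\end{equation}
Here $X_\alpha$ runs over the products of $m$ elements of a graded basis of $\fk v$, and $\mu_\alpha\in\CM$ depends linearly and continuously on $\mu$.

Let $\psi'$ be a second unitary character and $T'\ge1$. Suppose that $T'/T\le\varepsilon$ and $|(d\psi-d\psi')\circ d_{T'}|\le\varepsilon$, where $\varepsilon\le1$. Then for every $m$,
\begin{equation}\label{approx}
\|\theta_T^\psi-\theta_T^\psi*\chi_{T'}^{\psi'}\|_R\le C_m\varepsilon^mT^{R'},
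\end{equation}
uniformly for $\theta$ in bounded subsets of $\CS(V)$, with $R'$ depending only on $R$. To see this, twist so that $\psi'=1$ and apply \eqref{taylor} to $\delta_e-\chi$. By \eqref{deriv}, each of the $m$ factors of $d_{T'}(X_\alpha)$ contributes $O(\varepsilon)$.

\subsection{Flat vectors}
\begin{lemma}\label{flat}
For $v\in\pi$ the following are equivalent.
\begin{enumerate}
\item $v\in J\pi$.
\item $\theta_T^\psi v=O(T^{-\infty})$ for all $\theta\in\CS(V)$.
\item $\chi_T^\psi v=O(T^{-\infty})$.
\item $v=\sum_j\mu_jv_j$, where $\mu_j\in\psi^{-1}\CM_0$, $\sum_j\|\mu_j\|_R<\infty$ for all $R$, and $v_j\to0$.
\end{enumerate}
In (4), the $v_j$ may be chosen in the closed subrepresentation generated by $v$.
\end{lemma}
\begin{proof}
We may assume $\psi=1$. Formula \eqref{deriv} gives (1)$\Rightarrow$(2), which contains (3), and \eqref{taylor} gives (4)$\Rightarrow$(1). Assume (3) and put $\theta=\chi-\chi_2\in\CM_0$. Then
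\[
v=(\delta_e-\chi)v+\sum_{T=1,2,4,\dots}\Big(\theta_T\,(\chi_{\sqrt T}v)+(\theta_T-\theta_T*\chi_{\sqrt T})\,v\Big).
\]
In each product one factor is $O(T^{-\infty})$, by (3) or by \eqref{approx}, and the other has polynomial growth in each seminorm. By a diagonal argument there are scalars $c_T$, growing faster than every power of $T$, such that the small factors remain $O(T^{-\infty})$ after multiplication by $c_T$. Dividing the other factors by $c_T$ gives (4).
\end{proof}

\begin{proposition}\label{formal}
\begin{enumerate}
\item The functor $J$ is exact on $\Smod_V$.
\item A seminorm vanishing on $J\pi$ vanishes on $I_\psi^k\pi$ for some $k$.
\item If $J\pi$ is closed, then $\pi/J\pi\simeq\CJ_{V,\psi}(\pi)$ topologically, and $\mathrm H_i(\fk v,J\pi\otimes\psi^{-1})=0$ for all $i$.
\end{enumerate}
\end{proposition}
Part (2) and the first assertion of (3) are close to results of \cite{CWYZ}.
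\begin{proof}
Assume $\psi=1$. Lemma \ref{flat}(3) gives left exactness. Lemma \ref{flat}(4) gives surjectivity, because null sequences lift along surjections of Fr\'echet spaces.

For $v\in I_\psi^k\pi$ we have $v-\chi_Tv\in J\pi$. In a given seminorm, $\chi_Tv=O(T^{R'-k})$ with $R'$ independent of $k$ and $v$. This proves (2). If $J\pi$ is closed, (2) shows that $\pi/J\pi\to\CJ_V(\pi)$ is a topological embedding. Its image is dense and complete, so it is onto.

Let $V$ act diagonally on the Koszul complex $\wedge^\bullet\fk v\otimes\pi$. As $\fk v$ acts nilpotently on $\wedge^\bullet\fk v$, the flat chains are exactly those in $\wedge^\bullet\fk v\otimes J\pi$. By Lemma \ref{flat}, a flat cycle is $z=\sum\mu_jz_j$ with flat cycles $z_j\to0$. Cartan's formula gives $\exp X-1=\partial h_X+h_X\partial$, where $h_X=\int_0^1\exp(sX)(X\wedge\cdot)\,ds$. Since $\mu_j$ has total mass zero, $z=\partial\sum_j\int h_Xz_j\,d\mu_j(\exp X)$, and this series converges in $\wedge^\bullet\fk v\otimes J\pi$.
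\end{proof}

\begin{lemma}\label{trans}
Let $V=V''V'$, where $V',V''$ are graded subgroups and $V'$ is normal. Let $I',I''$ be their ideals, and $\pi^{(k)}=\pi/\ov{I'^k\pi}$. If $J_{V',\psi}\pi$ and all the $J_{V'',\psi}\pi^{(k)}$ are closed, then $J_{V,\psi}\pi$ is closed.
\end{lemma}
\begin{proof}
It suffices to show that $v$ is flat for $V$ if and only if its image in each $\pi^{(k)}$ is flat for $V''$. Counting degrees in a PBW basis gives $I_\psi^m\subset I''^k\U(\fk v)+I'^k\U(\fk v)$ for $m\gg k$, which proves the forward implication. Conversely, by Lemma \ref{flat}(3) the image of $v$ in $\pi/J_{V',\psi}\pi=\varprojlim\pi^{(k)}$ is flat for $V''$. Hence $v\in I''^m\pi+J_{V',\psi}\pi\subset I_\psi^m\pi$ for all $m$.
\end{proof}

\section{A resolvent estimate for the center}\label{sec-res}
In this section $G$ is connected and semisimple with finite center. Let $\fk h$ be a Cartan subalgebra of $\fk g_\BC$ containing $H$, with Weyl group $W$. Identify $\fk h$ with $\fk h^*$ by the Killing form $(\,,)$. Real parts and rationality refer to the span of the roots; thus $H$ is rational. Identify $\Zg$ with $\BC[\fk h]^W$, and for $x\in\fk h_\BR$ define $\Delta_x\in\Zg[s]$ by
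\[
\Delta_x(s)(\lambda)=\prod_{w\in W}\big(s-(w\lambda,x)\big).
\]

\begin{proposition}\label{resolvent}
Given $R\ge0$, there are $D>0$ and elements $b_\kappa\in\Zg$, $\kappa\in\BR$, with the following properties.
\begin{enumerate}
\item As $\kappa$ runs over any interval of length $D$, the $b_\kappa$ have no common zero.
\item For each $\kappa$ there are $C,m$ such that
\[
p(b_\kappa v)\le C(1+|s|)^m\,p_m(\Delta_H(s)v)\qquad(\re s=\kappa)
\]
for all $\pi\in\Smod_G$, all $v\in\pi$ and all seminorms $p$ of growth $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: reduction to one representation.}
Let $F$ be a tensor power of the adjoint representation, so large that $\|g\|^R/\|F(g)\|_{\rm HS}$ is square integrable. Let $G$ act by right translation on $L^2(G)$ and on $Q=L^2(G,\|F(g)\|_{\rm HS}^{-2}dg)$, and by left multiplication on $\End F$. The map
\[
\Pi:=L^2(G)\otimes\End F\longrightarrow Q,\qquad\phi\longmapsto\big(g\mapsto\operatorname{tr}(F(g)\phi(g))\big)
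\]
is bounded and equivariant. It is onto, since multiplication by $F(g)^*/\|F(g)\|_{\rm HS}^2$ is a linear right inverse. By the Dixmier--Malliavin theorem, $Q^\infty=\Pi^\infty/\Xi$ for a closed subrepresentation $\Xi$.

We will construct operators $\CR_s$ on $\Pi^\infty$, for $\re s=\kappa$, such that
\begin{equation}\label{goal}
\CR_s\Delta_H(s)=b_\kappa,\qquad\{(1+|s|)^{-m}\CR_s\}\text{ is equicontinuous},\qquad\CR_s\Xi\subset\Xi .
\end{equation}
This implies (2). Indeed, the $\CR_s$ descend to $Q^\infty$. For a linear form $\ell$ on $\pi$ with $|\ell|\le p$, the function $g\mapsto\ell(gv)$ lies in $Q^\infty$, and its $j$-th Sobolev norm is at most $C_jp_j(v)$. Now evaluate at the identity, which is continuous on $Q^\infty$, and take the supremum over $\ell$.

\smallskip
\textbf{Step 2: the spectrum of $\Pi$ and the elements $b_\kappa$.}
By the Plancherel theorem \cite{HC}, $L^2(G)$ is a direct integral of representations unitarily induced from discrete series of Levi subgroups. Hence there are a finite $W$-stable set $\CA$ of rational subspaces of $\fk h_\BR$, and a $W$-stable rational lattice $\Lambda$ containing the weight lattice, such that each fibre has infinitesimal character
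\[
\gamma+i\nu,\qquad\text{with }\ \fk a\in\CA,\quad\nu\in\fk a,\quad\gamma\in\Lambda\cap\fk a^\perp .
\]
A given type of a maximal compact subgroup $K$ occurs for only finitely many $(\gamma,\fk a)$.

Let $\mu_1,\dots,\mu_n$ be the weights of $\End F$, with multiplicity. By Kostant's theorem \cite[Theorem 5.1]{Ko}, each $z\in\Zg$ satisfies $\prod_j(z-z(\gamma+\mu_j+i\nu))=0$ on the smooth vectors of the corresponding fibre of $\Pi$. This space is therefore the sum of generalized eigenspaces for characters $\lambda=\gamma+\mu_j+i\nu$, and $(z-z(\lambda))^n=0$ on each of them.

Put $r_0=\max|\mu_j|$ and $r_1=r_0|H|+1$. A \emph{label} is a pair $(\xi,\fk a)\in\Lambda\times\CA$ with $|\pr_{\fk a}\xi|\le r_0$, and its \emph{span} is $\xi+\fk a_\BC$. To the character $\gamma+\mu_j+i\nu$ we attach the label $(\gamma+\mu_j,\fk a)$. The rational linear forms
\[
\ell_{\fk a,w}(\lambda)=(w\pr_{\fk a^\perp}\lambda,H)\qquad(\fk a\in\CA,\ w\in W)
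\]
are permuted by $W$ and map $\Lambda$ into a discrete subgroup $\Gamma\subset\BR$. Define
\[
\beta_\kappa=\prod_{\fk a,w}\ \prod_{c\in\Gamma,\ |c-\kappa|\le r_1}(\ell_{\fk a,w}-c)\in\Zg,\qquad b_\kappa=\beta_\kappa^n .
\]
For fixed $\lambda$, the set of $\kappa$ with $\beta_\kappa(\lambda)=0$ has measure at most $2r_1|\CA||W|$. This proves (1).

Fix $\kappa$. Call a label $(\xi,\fk a)$ \emph{good} if $|\ell_{\fk a,w}(\xi)-\kappa|>r_1$ for all $w$. This notion is $W$-invariant, and $\beta_\kappa$ vanishes on the span of every other label. If $x\in\xi+\fk a$ and $|x|\le|\xi|$, then $|\pr_{\fk a}x|\le r_0$. So a good label satisfies
\begin{equation}\label{gap}
|(wx,H)-\kappa|>1\qquad(w\in W,\ x\in\xi+\fk a,\ |x|\le|\xi|).
\end{equation}

For a finite set $C\subset\BC^\times$, define the polynomial $q_C(x)=x^{-1}\big(1-\prod_{c\in C}(1-x/c)^n\big)$. On each fibre put
\[
\CR_s=q_C(\Delta_H(s))\,b_\kappa,
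\]
where $C$ consists of the values of $\Delta_H(s)$ at the characters with good label. These values have modulus at least $1$ by \eqref{gap}, so the degree and the coefficients of $q_C$ are uniformly bounded. The image of $b_\kappa$ lies in the eigenspaces with good label, and there $q_C(\Delta_H(s))$ inverts $\Delta_H(s)$. Thus $\CR_s$ commutes with $G$ and has the first two properties in \eqref{goal}. It remains to prove that $\CR_s\Xi\subset\Xi$.

\smallskip
\textbf{Step 3: inversion outside a ball.}
Let $\Pi_\varrho\subset\Pi^\infty$ be the closed subrepresentation of vectors whose components lie, almost everywhere, in the sum of the eigenspaces with $|\re\lambda|\le\varrho$. Let $e\in\fk h_\BR$ be a unit vector. We claim:
\begin{equation}\label{ball}
\text{if }\re\zeta>\varrho,\ x\in\Pi_\varrho\text{ and }\Delta_e(\zeta)x\in\Xi,\text{ then }x\in\Xi .
\end{equation}
The polynomials $q_C$ provide an inverse $\Delta_e(\zeta)^{-1}$ on $\Pi_\varrho$. It is holomorphic for $\re\zeta>\varrho$, and of polynomial growth for $\re\zeta\ge\varrho+1$. We must show that it preserves $\Xi\cap\Pi_\varrho$. This is the space of smooth vectors of its closure in $\Pi$, so analytic vectors are dense in it \cite{Ne,Po}. Let $x$ be such a vector.

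Put $d=|W|$ and write $\Delta_e(\zeta)=\zeta^d(1-B)$, where $B=\sum_{j=1}^d\zeta^{-j}z_j$ and $z_j\in\Zg$ has degree $\le j$. For every $m$,
\[
\Delta_e(\zeta)^{-1}x\equiv\Delta_e(\zeta)^{-1}B^mx\pmod\Xi .
\]
By analyticity, a fixed Sobolev norm of $B^mx$ is at most $d^m\max_{m\le k\le dm}(C_1k/|\zeta|)^k$. This is at most $2^{-m}$ if $m=\lfloor\varepsilon|\zeta|\rfloor\ge1$ with $\varepsilon$ small. The image of $\Delta_e(\zeta)^{-1}x$ in $Q$ is therefore holomorphic and $O(e^{-\varepsilon'|\zeta|})$ on a half-plane, with $\varepsilon'>0$. Such a function vanishes identically. This proves \eqref{ball}.

\smallskip
\textbf{Step 4: $\CR_s$ preserves $\Xi$.}
By density it suffices to consider a $K$-finite $x\in\Xi$. Its components involve only a finite $W$-stable set of labels, and we consider only these labels. Suppose that the image $y$ of $\CR_sx$ in $Q^\infty$ is non-zero. Choose $z\in\Zg$ such that the annihilator $\wp$ of $zy$ in $\Zg$ is a prime ideal. Let $Y\subset\fk h$ be an irreducible variety lying over $\wp$.

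Since $b_\kappa x\in\Xi$, we have $\Delta_H(s)\in\wp$. Hence $(w\lambda,H)=s$ on $Y$ for some $w\in W$.

Call a good label \emph{relevant} if the span of one of its $W$-conjugates contains $Y$. The spans of the remaining good labels form a $W$-stable closed set not containing $Y$. Choose $z'\in\Zg\setminus\wp$ vanishing on this set, and put $x'=z'^nz\CR_sx$. The image of $x'$ in $Q^\infty$ is non-zero and is killed by $\wp$. The components of $x'$ lie in eigenspaces with relevant labels. Choose a relevant label $(\xi,\fk a)$ with $\varrho=|\xi|$ maximal. Then $x'\in\Pi_\varrho$, and after conjugating the label we have
\[
Y\subset Y':=\{\lambda\in\xi+\fk a_\BC:(w\lambda,H)=s\}.
\]
By \eqref{gap}, the real affine space $\re Y'$ misses the closed ball of radius $\varrho$. Let $x_0$ be its point nearest to the origin, and $e=x_0/|x_0|$. Then $(\lambda,e)$ takes a constant value $\zeta$ on $Y'$, with $\re\zeta=|x_0|>\varrho$. Hence $\Delta_e(\zeta)\in\wp$, so $\Delta_e(\zeta)x'\in\Xi$. Now \eqref{ball} gives $x'\in\Xi$, a contradiction.
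\end{proof}

\section{The stabilization theorem}
Fix $\pi\in\Smod_G$. We call $(V,\psi)$ \emph{stable} if $J_{V,\psi}\pi$ is closed, and use the same word for Whittaker pairs.

\subsection{The trivial character}
We first compare smoothing along $G$ with smoothing along $N$.

\begin{lemma}\label{weak}
Let $w_t\in\pi$ be indexed by an unbounded subset of $[0,\infty)$, with $e^{-rt}w_t$ bounded for some $r$. If $\varphi a_tw_t=O(e^{-\infty t})$ for all $\varphi\in\CD(G)$, then $\theta a_tw_t=O(e^{-\infty t})$ for all $\theta\in\CS(N)$.
\end{lemma}
\begin{proof}
Fix $p$ and $k>0$. By the Banach--Steinhaus theorem, there is $m$ such that $p(\varphi a_tw_t)\le Ce^{-2kt}\|\varphi\|_{C^m}$ for all $\varphi$ supported in a fixed compact set. Take $\omega\in C_c^\infty(\ov{\fk p})$, supported in a fixed small ball, with integral $1$ and vanishing moments of orders $1,\dots,M$. Let $\omega_\varepsilon$ be its push-forward under $Y\mapsto\exp\varepsilon Y$.

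Write $\theta$ as a rapidly convergent sum of left translates of functions with fixed compact support. Since $N\times\ov P\to G$ is an open embedding, we get
\[
p(\theta\,\omega_\varepsilon a_tw_t)\le C'e^{-2kt}\varepsilon^{-m'},\qquad m'=m+\dim\ov P .
\]
As $\Ad(a_t^{-1})$ is bounded on $\ov{\fk p}$, Taylor's formula gives $p((\omega_\varepsilon-1)a_tw_t)\le C''\varepsilon^Me^{r't}$, with $r'$ independent of $M$. Take $\varepsilon=e^{-kt/m'}$ and $M$ large.
\end{proof}

\begin{theorem}\label{untwisted}
The subspace $J_N\pi=\bigcap_k\fk n^k\pi$ is closed.
\end{theorem}
\begin{proof}
We may replace $G$ by the connected subgroup with Lie algebra $[\fk g,\fk g]$. Since $a_tX=e^{-jt}Xa_t$ for $X\in\fk g_j$, each $v\in J_N\pi$ satisfies
\begin{equation}\label{qual}
\varphi a_tv=O(e^{-\infty t})\qquad(\varphi\in\CD(G)).
\end{equation}
We make this uniform in $v$. Fix $p$ of growth $R$, let $\|a_t\|^R\le e^{R_1t}$ for $t\geq 0$, and take $D$ and $b_\kappa$ from Proposition \ref{resolvent}. Put $A=\Zg[s]$. Let $\fk I_\kappa$ be the set of $\alpha\in A$ such that for every $\varphi\in\CD(G)$ there is a seminorm $q$ on $\pi$ with
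\[
p(\varphi\,\alpha(H)a_tv)\le e^{-\kappa t}q(v)\qquad(v\in J_N\pi,\ t\ge0).
\]
These sets are ideals, and they decrease as $\kappa$ increases. By varying $\varphi$, the same bound holds for every $p_m$ and for all $t$-derivatives. We will show that $\fk I_\kappa=A$ for all $\kappa$.

\smallskip
\textbf{Step 1: a differential equation.}
The Harish-Chandra homomorphism relative to $\ov{\fk p}$ gives $\Delta_H(H+c_0)\in\U(\fk g)\ov{\fk n}$, where $c_0=\frac12\operatorname{tr}(\ad H|_{\ov{\fk n}})$. Let $\fk L_k$ be the left ideal generated by the elements of $\U(\ov{\fk n})$ of $H$-weight $\le-k$. If $Y\in\U(\ov{\fk n})$ has weight $-j$, then
\[
Y\Delta_H(H+c_0-j)=\Delta_H(H+c_0)Y\in\fk L_{j+1}.
\]
By induction, $\Theta_k(s)=\prod_{0\le j<k}\Delta_H(s+c_0-j)$ satisfies $\Theta_k(H)\in\fk L_k$. Since $Ya_t=e^{-jt}a_tY$, it follows that $\Theta_k\in\fk I_{k-R_1}$.

\smallskip
\textbf{Step 2: if $c\in\BR$ and $\alpha\,\Delta_H(s+c)^m\in\fk I_\kappa$, then $\alpha\,b_{\kappa'+c}^m\in\fk I_{\kappa'}$ for all $\kappa'<\kappa$.}
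Let $\beta$ be a smooth function equal to $0$ for $t\le-1$ and to $1$ for $t\ge0$. For $v\in J_N\pi$ put
\[
u(t)=\beta(t)\,\varphi\,\alpha(H)a_tv,\qquad\widehat u(s)=\int_\BR e^{st}u(t)\,dt .
\]
By \eqref{qual}, $\widehat u$ is entire, and Fourier inversion is valid on every vertical line. The function $\Delta_H(s+c)^m\widehat u(s)$ is the transform of $\Delta_H(-\partial_t+c)^mu$. By hypothesis, each derivative of the latter is bounded in each $p_j$ by $e^{-\kappa t}q(v)$, for a suitable $q$. So for all $j,l$ there is $q$ with
\[
p_j\big(\Delta_H(s+c)^m\widehat u(s)\big)\le(1+|s|)^{-l}q(v)\qquad(\re s=\kappa').
\]
Since $b_{\kappa'+c}$ and $\Delta_H(s+c)$ are central, Proposition \ref{resolvent} can be applied $m$ times. It gives $p(b_{\kappa'+c}^m\widehat u(s))\le(1+|s|)^{-2}q'(v)$ on this line. Fourier inversion proves the claim.

\smallskip
\textbf{Step 3: descent on the dimension.}
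Let $X_\kappa\subset\operatorname{Spec}A$ be the zero set of $\fk I_\kappa$, and let $\wp$ be a minimal prime over $\fk I_\kappa$. By Step 1, $\wp$ contains $\Delta_H(s+c)$ for some real $c$. By minimality, there are $\alpha\notin\wp$ and $m$ with $\alpha\Delta_H(s+c)^m\in\fk I_\kappa$. By Proposition \ref{resolvent}(1), there is $\kappa'\in[\kappa-D-1,\kappa-1]$ with $b_{\kappa'+c}\notin\wp$. Step 2 now shows that $\fk I_{\kappa-D-1}\not\subset\wp$.

Thus the closed subset $X_{\kappa-D-1}$ of $X_\kappa$ contains no irreducible component of $X_\kappa$. After $1+\dim A$ such steps we reach the empty set. As $\kappa$ was arbitrary, $\fk I_\kappa=A$ for all $\kappa$. This is \eqref{stab}.

By continuity, \eqref{stab} holds for all $v\in\ov{J_N\pi}$. For such $v$, Lemma \ref{weak} gives $\chi_{e^t}v=a_t^{-1}\chi a_tv=O(e^{-\infty t})$. Hence $v\in J_N\pi$ by Lemma \ref{flat}.
\end{proof}

Conversely, closedness, \eqref{qual} and the Banach--Steinhaus theorem give \eqref{stab} for the original group $G$.

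\subsection{Uniform flatness}
Fix $S$ and grade $\fk g$ by $S$. Put $V=V_S$ and $G_0=Z_G(S)$. The group $G_0$ has finitely many orbits on $\fk g_{-2}$ \cite{Vi}. For $\xi\in\fk g_{-2}$ we write $J_\xi$ and $\theta_T^\xi$ for $J_{V,\psi_\xi}$ and $\theta_T^{\psi_\xi}$. Repeated use of \eqref{deriv} with $X\in\fk g_2$ gives, for any $v\in\pi$,
\begin{equation}\label{far}
p(\theta_T^\xi v)\le C_kT^{R'}(1+|\xi|)^{-k},
\end{equation}
with $R'$ independent of $k$, uniformly for $\theta$ in bounded subsets of $\CS(V)$.

\begin{lemma}\label{uniform}
Let $Z\subset\fk g_{-2}$ be closed and semialgebraic, and suppose that $(S,\xi)$ is stable for all $\xi\in Z$. If $v\in\bigcap_{\xi\in Z}J_\xi\pi$, then for all $p$ and $l$,
\[
\sup_{\xi\in Z}\,(1+|\xi|)^l\,p(\chi_T^\xi v)=O(T^{-\infty}).
\]
\end{lemma}
\begin{proof}
By \eqref{far} we may take $l=0$. We use induction on the number of orbits meeting $Z$. Let $\CO$ be one of maximal dimension. Then $Z'=Z\setminus\CO$ is closed. Put $\rho(\xi)=\min(1,\dist(\xi,Z'))$, and fix $\xi_0\in Z\cap\CO$.

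The function $\inf\{\|g\|:g\in G_0,\ g\xi_0=\xi\}$ on $Z\cap\CO$ is semialgebraic and locally bounded. By the \L ojasiewicz inequality it is bounded by a constant times a power of $(1+|\xi|)/\rho(\xi)$. If $g\xi_0=\xi$, then
\[
\chi_T^\xi v=g\,(g^{-1}\chi g)_T^{\xi_0}\,g^{-1}v,\qquad g^{-1}v\in J_{\xi_0}\pi .
\]
Fix $k$. The bilinear maps $(\theta,w)\mapsto T^{k+1}\theta_T^{\xi_0}w$ on the Fr\'echet space $\CS(V)\times J_{\xi_0}\pi$ are pointwise bounded, hence equicontinuous. So for some $M\ge1$,
\[
p(\chi_T^\xi v)\le CT^{-k-1}\big((1+|\xi|)/\rho(\xi)\big)^M\qquad(\xi\in Z\cap\CO).
\]
Put $\eta=1/(2M)$. This bound is $O(T^{-k})$ when $1+|\xi|\le T^\eta$ and $\rho(\xi)\ge T^{-\eta}$. When $1+|\xi|>T^\eta$, use \eqref{far}. When $\rho(\xi)<T^{-\eta}$, choose $\xi'\in Z'$ with $|\xi-\xi'|<T^{-\eta}$, and put $T'=T^{\eta/4}$. By \eqref{approx}, $\chi_T^\xi v=\chi_T^\xi\chi_{T'}^{\xi'}v+O(T^{-\infty})$, and the induction hypothesis applies.
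\end{proof}

\begin{corollary}\label{affine}
In Lemma \ref{uniform}, suppose that $Z=f+\fk w$ is an affine subspace. Let $V'\subset V$ be the subgroup whose Lie algebra is the annihilator of $\fk w$. Then $J_{V',\psi_f}\pi=\bigcap_{\xi\in Z}J_\xi\pi$. In particular, $(V',\psi_f)$ is stable.
\end{corollary}
\begin{proof}
The inclusion $\subset$ is clear. Write $\fk v=\fk v'\oplus\fk v''$ with $\fk v''\subset\fk g_2$. In exponential coordinates take a product mollifier $\chi=\chi'\otimes\chi''$ with $\chi''(0)\ne0$. Fourier inversion gives $\int_Z\chi_T^\xi v\,d\xi=cT^{-2\dim\fk w}(\chi')_T^fv$ with $c\ne0$. Now apply Lemmas \ref{uniform} and \ref{flat}.
\end{proof}

\subsection{Neutral pairs}
\begin{proposition}\label{neutral}
If $(e,h,f)$ is an $\fk{sl}_2$-triple in $\fk g$, then $(h,f)$ is stable.
\end{proposition}
\begin{proof}
Grade $\fk g$ by $h$, extend $d_T$ to $\fk g$, and put $V=V_h$, $\psi=\psi_f$ and $[\theta]_T=\theta_T^\psi$. For $Y\in\fk g_{\le0}$ and $n\in V$, put
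\[
Y_T=T^{-2}d_T(Y),\qquad c_Y(n)=\langle\Ad(n)f,Y\rangle .
\]
For $Y\in\fk g_j$, the polynomial $c_Y$ is homogeneous of degree $2-j>0$. Since $\ad f$ is injective on $\fk v$, the differentials of the $c_Y$ at the identity span $\fk v^*$. By homogeneity, suitable $c_Y$ form a system of polynomial coordinates on $V$ centered at the identity.

We have $Y_T\,d_T(n)v=T^{-2}d_T(n)\,d_T(\Ad(n^{-1})Y)v$. Split $\Ad(n^{-1})Y$ along $\fk g=\fk v\oplus\fk g_{\le1}$, and integrate the $\fk v$-component by parts. This gives
\begin{equation}\label{calc}
Y_T[\theta]_Tv=[ic_Y\theta]_Tv+\sum_bT^{-m_b}[D_{Y,b}\theta]_T\,u_bv .
\end{equation}
The sum is finite, $m_b\ge1$, $u_b\in\BC\oplus\fk g$, and the $D_{Y,b}$ are differential operators with polynomial coefficients, linear in $Y$.

Fix $p$ and $\phi\in\CS(\fk g_{\le0})$. Let $\phi^T(Y)=\phi(Y)\omega_0(Y/T)$, where $\omega_0$ is smooth, supported in the unit ball, and equal to $1$ near $0$. For large $T$ put
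\[
\Phi_T=\int\phi^T(Y)\exp(Y_T)\,dY .
\]
Choose $\omega\in C_c^\infty(V)$ equal to $1$ near the identity, and put $W_T=\int_V\omega(d_T^{-1}n)\psi(n)^{-1}n\,dn$. Thus $W_T=T^{\nu}[\omega]_T$, where $\nu=\operatorname{tr}(\ad h|_{\fk v})$.

\smallskip
\textbf{Step 1: if $v\in\ov{I_\psi\pi}$ and $\eta>0$, then $p(\Phi_TW_{T^{1+\eta}}v)=O(T^{-\infty})$.}
A function $\theta\in C_c^\infty(V\setminus\{1\})$ is a sum of functions $c_Y\theta'$ with $\theta'$ of the same kind. Iterating \eqref{calc} $m$ times, we write $[\theta]_{T'}v$ as a finite sum of terms
\[
T'^{-a}\,Y_{1,T'}\cdots Y_{l,T'}\,[\theta']_{T'}\,uv,\qquad a+l\ge m,\quad u\in\U(\fk g),
\]
with homogeneous $Y_i\in\fk g_{\le0}$.

We have $[Y_T,Y'_T]=T^{-2}[Y,Y']_T$. So in the coordinates $Y\mapsto\exp Y_T$, the invariant vector field defined by $Y'_T$ is bounded with all derivatives on $|Y|\le T$, uniformly in $T$. Hence $\Phi_T*Y_{1,T}\cdots Y_{l,T}$ is a measure of bounded mass and bounded support. Also $Y_{T'}=(T/T')^{2-j}Y_T$ for $Y\in\fk g_j$. Therefore
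\begin{equation}\label{annulus}
p(\Phi_T[\theta]_{T'}v)\le T'^{R'}(T/T')^mq(v)\qquad(T'\ge T,\ v\in\pi),
\end{equation}
where $q$ depends on $m$ but $R'$ does not.

By \eqref{deriv} and \eqref{annulus}, $\Phi_TW_{T'}v\to0$ in $p$ as $T'\to\infty$ whenever $v\in I_\psi\pi$. Moreover $W_{2T'}-W_{T'}=T'^{\nu}[\theta]_{T'}$ for a fixed $\theta\in C_c^\infty(V\setminus\{1\})$. Summing \eqref{annulus} over $T'=2^iT^{1+\eta}$, $i\ge0$, we obtain for every $k$ a seminorm $q$ with $p(\Phi_TW_{T^{1+\eta}}v)\le T^{-k}q(v)$ on $I_\psi\pi$. This bound passes to the closure.

\smallskip
\textbf{Step 2: removing $\Phi_T$.}
Consider the assertion
\[
(*)_\kappa\qquad p([\theta]_Tv)=O(T^{-\kappa})\quad\text{for all }\theta\in\CS(V)\text{ and }v\in\ov{J_{V,\psi}\pi}.
\]
It holds for some $\kappa$ by moderate growth. By Lemma \ref{flat}, it suffices to show that $(*)_\kappa$ implies $(*)_{\kappa+1/2}$. For fixed $v$, the Banach--Steinhaus theorem bounds the constant in $(*)_\kappa$ by a Schwartz seminorm of $\theta$. This applies also to the vectors $u_bv$, because $\ov{J_{V,\psi}\pi}$ is $\fk g$-stable.

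Let $\omega^T=\omega\circ d_{T^\eta}^{-1}$, so that $[\omega^T]_T=T^{-\nu}W_{T^{1+\eta}}$. Differentiate $\exp((1-s)Y_T)[e^{isc_Y}\omega^T]_Tv$ in $s\in[0,1]$, and use \eqref{calc} and $(*)_\kappa$. For $|Y|\le T$ this gives
\[
p\big(\exp(Y_T)[\omega^T]_Tv-[e^{ic_Y}\omega^T]_Tv\big)\le C\,T^{-\kappa-1+M\eta}(1+|Y|)^M,
\]
with $M\ge1$ independent of $\eta$. Take $\eta=1/(2M)$.

Since the $c_Y$ contain a polynomial coordinate system, any $\theta\in\CS(V)$ equals $\int\phi(Y)e^{ic_Y}dY$ for some $\phi\in\CS(\fk g_{\le0})$. Then $\omega^T\int\phi^T(Y)e^{ic_Y}dY=\theta+O(T^{-\infty})$ in $\CS(V)$. Integrating the last estimate against $\phi^T$ yields
\[
p\big(T^{-\nu}\Phi_TW_{T^{1+\eta}}v-[\theta]_Tv\big)=O(T^{-\kappa-1/2}).
\]
By Step 1, this is $(*)_{\kappa+1/2}$.
\end{proof}

\subsection{Root exchange}
\begin{lemma}\label{exchange}
Let $V'\subset V$ be graded unipotent subgroups of $G$ with $\fk v=\fk v'\oplus\BR X$ and $X$ homogeneous. Let $\psi$ be a unitary character of $V$ with $d\psi(X)=0$. Suppose that a nilpotent $Y\in\fk g$ satisfies
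\[
[Y,\fk v]\subset\fk v',\qquad d\psi([Y,\fk v'])=0,\qquad d\psi([Y,X])=i .
\]
If $(V',\psi)$ is stable, then so is $(V,\psi)$.
\end{lemma}
\begin{proof}
By Lemma \ref{trans}, it suffices to show that $X$ is a topological embedding of each $\pi^{(k)}$ into itself, for then every $X^m\pi^{(k)}$ is closed. This property passes to extensions. So we may work on $E=\ov{I'^j\pi}/\ov{I'^{j+1}\pi}$, where $V'$ acts by $\psi$ and $e^{yY}e^{xX}=e^{ixy}e^{xX}e^{yY}$.

Fix $\phi\in C_c^\infty(\BR)$ with $\phi(0)\ne0$, and put $w_v(x)=\int\phi(y)e^{ixy}e^{yY}v\,dy$. The map $v\mapsto w_v$ is continuous from $E$ to $\CS(\BR,E)$, and $\int w_v(x)\,dx$ is a fixed non-zero multiple of $v$. The commutation relation gives
\[
\frac d{dx}\big(e^{xX}w_v(x)\big)=e^{xX}w_{Xv}(x).
\]
Differentiation is a topological embedding of $\CS(\BR,E)$ into itself, and multiplication by $e^{xX}$ is an automorphism. Hence $Xv_j\to0$ implies $w_{v_j}\to0$, and so $v_j\to0$.
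\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{reduction}}
We prove that $(S,f)$ is stable by descending induction on $\dim\Ad(G)f$, for all $S$ at once. By the graded Jacobson--Morozov theorem, there is a triple $(e,h,f)$, zero if $f=0$, which commutes with $z=S-h$. For $t\ge1$ put $S_t=h+tz$ and $V(t)=V_{S_t}$. Each $(S_t,f)$ is a Whittaker pair, and $V(t)$ is locally constant outside a finite set of $t$.

For large $t$ we have $V(t)=V''U$, where $U=\exp\fk g^z_{>0}$ and $V''=\exp(\fk g^z_0\cap\fk g^h_{\ge2})$. Here $U$ is the unipotent radical of a parabolic subgroup, and $\psi_f$ is trivial on $U$. Apply Theorem \ref{untwisted} to $U$, and Proposition \ref{neutral} to the representations $\pi/\ov{\fk u^k\pi}$ of $Z_G(z)$. By Lemma \ref{trans}, $(S_t,f)$ is stable for large $t$.

We now decrease $t$. Let $\fk g_{j,c}$ be the subspace on which $S_t$ acts by $j$ and $z$ by $c$, and grade $\fk g$ by $S_t$. For small $\epsilon>0$,
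\[
\fk v(t+\epsilon)=\fk g_{>2}\oplus\fk g_{2,\ge0},\qquad\fk v(t)=\fk g_{>2}\oplus\fk g_2,\qquad\fk v(t-\epsilon)=\fk g_{>2}\oplus\fk g_{2,\le0}.
\]

\emph{From $t+\epsilon$ to $t$.} Adjoin basis vectors $X\in\fk g_{2,-c}$ one at a time, in order of increasing $c>0$. On $\fk g_{2,-c}$ the element $h$ acts by $2+tc>0$, so $\ad f$ embeds this space in $\fk g_{0,-c}=\fk g_{0,c}^*$. Hence there is $Y\in\fk g_{0,c}$ such that $\langle f,[Y,\cdot\,]\rangle$ equals $1$ on $X$ and vanishes on the vectors of $\fk g_{2,-c}$ adjoined earlier. The other hypotheses of Lemma \ref{exchange} hold for reasons of degree. So $(S_t,f)$ is stable.

\emph{From $t$ to $t-\epsilon$.} By Corollary \ref{affine}, it suffices to show that $(S_t,\xi)$ is stable for every $\xi\in f+\fk g_{-2,<0}$. We have $\Ad(\exp sz)\xi\to f$ as $s\to+\infty$, and $\fk g_{-2}=[\fk g_0,f]\oplus(\ker\ad e\cap\fk g_{-2})$. Therefore $\xi$ is conjugate under $Z_G(S_t)$ to a nilpotent point of the Slodowy slice $f+\ker\ad e$. This point is either $f$, which was just treated, or has an orbit of larger dimension, which is covered by induction.

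After finitely many steps we reach $t=1$. This proves Theorem \ref{main}. Theorem \ref{reduction} follows from Proposition \ref{formal}, the snake lemma and the long exact homology sequence. The bijections on homology are homeomorphisms by the open mapping theorem.\qed

\section{Canonical Bernstein--Zelevinsky filtration}
\subsection{General parabolic subgroups}
\begin{proof}[Proof of Theorem \ref{BZ}]
For $\xi\in\fk g_{-j}$, the pair $(2H/j,\xi)$ is a Whittaker pair with group $N_j$. So $\pi_\ell$ is closed by Theorem \ref{main}. It is $\fk g$-stable and functorial. It is $P$-stable because $N$ fixes every $\psi_\xi$ and $L$ preserves every orbit.

By Corollary \ref{affine} with $Z=\fk g_{-j}$, a vector that is flat at all points of $\fk g_{-j}$ is flat at $0\in\fk g_{-j-1}$. Induction on $j$ gives $\pi_r\subset J_{N_j}\pi$ for all $j$, so $\pi_r=0$. The first part of (1) is in Theorem \ref{reduction}. The injection in (1) sends $v$ to the function $g\mapsto gv\bmod J_\xi\pi$ on $P$.

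Let $N$ be abelian, so that $\widehat N=\fk g_{-1}$, and put $\Omega=\widehat N\setminus Z_\ell$. For $\xi\in Z_\ell$, an element of $\CS(\Omega)$ acts by a measure in $\psi_\xi^{-1}\CM_0$. As $\pi_\ell$ is closed, it contains the image $\CS(\Omega)\cdot\pi$ of $\CS(\Omega)\widehat\otimes\pi$.

Conversely, let $v\in\pi_\ell$. Choose a Whitney partition of unity $\sum\phi_i^2=1$ on $\Omega$, with $\phi_i$ supported in a ball of center $\eta_i$ and radius $r_i\le1$ comparable to $\min(1,\dist(\eta_i,Z_\ell))$. Put $\epsilon_i=r_i/(1+|\eta_i|)$. Then $\sum\epsilon_i^k<\infty$ for large $k$, and each seminorm of $\CS(\Omega)$ is bounded on $\phi_i$ by a constant times a power of $\epsilon_i^{-1}$.

With dilations defined by $S=2H$, the function $\phi_i$ acts as $(\theta_i)_T^{\eta_i}$, where $T=r_i^{-1/2}$ and the $\theta_i$ are bounded in $\CS(N)$. For small $r_i$, apply \eqref{approx} with $T'=\sqrt T$ at the point of $Z_\ell$ nearest to $\eta_i$. Together with Lemma \ref{uniform} and \eqref{far}, this gives $\phi_iv=O(\epsilon_i^k)$ for all $k$. Thus $\sum\phi_i\otimes\phi_iv$ converges in $\CS(\Omega)\widehat\otimes\pi$, and its image is $v$.

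If $\CO_\ell$ is open, so are all later orbits. Then $\pi_\ell=\bigoplus_{i\ge\ell}\CS(\CO_i)\cdot\pi$, as in \cite[Lemma 3.7]{WY}. For nuclear $\pi$, the summand $\CS(\CO_\ell)\cdot\pi$ is the Schwartz induction of the twisted Jacquet module by \cite[Proposition 3.8]{WY}.
\end{proof}

\subsection{Mirabolic case}
We use the following result of \cite{CWYZ}; see also \cite[Proposition 3.8]{WY}. For $\sigma\in\Smod_{M_m}$, the space $\Psi\sigma$ is Hausdorff, and there is a natural continuous equivariant bijection $I(\Psi\sigma)\to\CS(\widehat{V_m}\setminus\{0\})\cdot\sigma$.

\begin{proof}[Proof of Theorem \ref{GL}]
We first show that $J_{V_{n-k}}\Psi^k\pi$ is closed for $k\le n-2$. Let $V=V_{n-k}V_{n-k+1}\cdots V_n$. Let $\psi$ be the character of $V$ that is trivial on $V_{n-k}$ and defines $\Psi$ on each of the other factors. By Theorem \ref{main}, $E_0=\pi/J_{V,\psi}\pi$ is a Fr\'echet $\fk g$-module. For $i<k$, let $E_{i+1}$ be the space of $(\fk v_{n-i},d\psi)$-coinvariants of $E_i$. We show by induction that each $E_i$ is Hausdorff.

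The Lie algebra $\fk m_{n-i}$ acts on $E_i$. Put $x_l=X_l-d\psi(X_l)$ for a basis $X_l$ of $\fk v_{n-i}$. By Proposition \ref{formal}(2), every seminorm on $E_i$ vanishes on $x^\alpha E_i$ for large $|\alpha|$, so $\BC[[x]]$ acts by continuous operators. Since the orbit of $\psi|_{V_{n-i}}$ is open, there are $Y_j\in\fk m_{n-i}\otimes\BC$ with $[Y_j,x_l]=\delta_{jl}+(\text{a linear form in }x)$. Inverting this matrix over $\BC[[x]]$ gives continuous operators $\partial_j$ with $[\partial_j,x_l]=\delta_{jl}$. With the factors of $\partial^\alpha$ in a fixed order, the series
\[
\sum_\alpha\frac{(-x)^\alpha\partial^\alpha}{\alpha!}
\]
defines a continuous operator. It kills $\sum x_lE_i$, and it is the identity modulo this subspace. So $\sum x_lE_i$ is its kernel, and $E_{i+1}$ is Hausdorff.

By Proposition \ref{formal}(1), $J_{V,\psi}\pi$ maps onto $J_{V_{n-k}}\Psi^k\pi$. Hence $E_k=\Psi^k\pi/J_{V_{n-k}}\Psi^k\pi$, which proves closedness.

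The partition of unity argument above, with $Z_\ell=\{0\}$, uses only Lemma \ref{flat} and this closedness. It gives $J_{V_{n-k}}\Psi^k\pi=\CS(\widehat{V_{n-k}}\setminus\{0\})\cdot\Psi^k\pi$. We obtain exact sequences of Fr\'echet representations
\[
0\longrightarrow I(\Psi^{k+1}\pi)\longrightarrow\Psi^k\pi\longrightarrow D^{k+1}\pi\longrightarrow0 .
\]
Applying the exact functor $I^k$ \cite{CS} yields the filtration. Finally, $\Psi^{k}$ is right exact, and these sequences show by induction that it preserves injections. So $D^{k+1}$ is exact by Proposition \ref{formal}.
\end{proof}

\section{Second adjointness}
We prove Theorem \ref{adjoint}. Put $\tau=\sigma\otimes\delta_P^{1/2}$, extended trivially to $\ov P$. It satisfies the same growth hypothesis as $\sigma$, and $\Ind_{\ov P}^G\sigma$ is the space of smooth $\tau$-valued densities on $G/\ov P$. We use two standard descriptions of it; see \cite{CS}.

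First, it is the space of $\ov P$-coinvariants of the smooth compactly supported $\tau$-valued measures on $G$. Write $[\varphi,x]$ for the class of $\varphi\otimes x$. The formula $B(\varphi,x)=A[\varphi,x]$ identifies the maps $A\in\Hom_G(\Ind_{\ov P}^G\sigma,\pi)$ with the separately continuous bilinear maps $B:\CD(G)\times\tau\to\pi$ such that
\begin{equation}\label{balanced}
B(\delta_g*\varphi,x)=gB(\varphi,x),\qquad B(\varphi*\delta_b,x)=B(\varphi,bx)\qquad(g\in G,\ b\in\ov P).
\end{equation}
Second, extension by zero from the open cell $N\subset G/\ov P$ embeds $\CS(N,\tau)$ as a $(\fk g,P)$-submodule.

\smallskip
\textbf{Step 1: from $A$ to an $L$-map.}
Let $\chi$ be a mollifier on $N$, and put
\[
y_A(x)=A(\chi\otimes x)\bmod J_N\pi\ \in\CJ_N(\pi).
\]
If $\theta\in\CS(N)\cap\CM_0$, then $\chi_T*\theta=O(T^{-\infty})$ in $\CS(N)$ by \eqref{deriv} and \eqref{taylor}. So $A(\theta\otimes x)$ is flat, and $y_A$ is independent of $\chi$. As $L$ permutes the mollifiers, $y_A$ is $L$-equivariant.

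An element $Y\in\ov{\fk n}$ acts on the open cell by a differential operator with polynomial coefficients, and it kills the distribution $\delta_e\otimes x$. Thus $Y(\chi\otimes x)=Y((\chi-\delta_e)\otimes x)$ annihilates all polynomials, and lies in $(\CS(N)\cap\CM_0)\otimes\tau$. Hence $y_A\in\Hom_L(\tau,\CJ_N(\pi)^{\ov{\fk n}})$.

\smallskip
\textbf{Step 2: from an $L$-map to $B$.}
Call a sequence $(v_m)$ \emph{moderate} if $e^{-rm}v_m$ is bounded for some $r$. By \eqref{stab},
\begin{equation}\label{kill}
\varphi a_mw_m=O(e^{-\infty m})\quad\text{for every moderate sequence $(w_m)$ in }J_N\pi .
\end{equation}
Let $y\in\Hom_L(\tau,\CJ_N(\pi)^{\ov{\fk n}})$ and $x\in\tau$. By the hypothesis on $\sigma$, there is $r$, independent of $x$, with $e^{-rm}y(a_{-m}x)\to0$. Null sequences lift to $\pi$, so $y(a_{-m}x)$ has a moderate lift $(v_m)$. Define
\[
B_y(\varphi,x)=\lim_{m\to\infty}\varphi a_mv_m=\varphi v_0+\sum_{m\ge0}\varphi a_m(a_1v_{m+1}-v_m).
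\]
The vectors $a_1v_{m+1}-v_m$ are flat. By \eqref{kill}, the limit exists, is independent of the lift, and is approached at the rate $O(e^{-\infty m})$. In particular $B_y$ is bilinear.

It is continuous in $\varphi$ by the Banach--Steinhaus theorem. If $x_i\to0$, then by equicontinuity the double sequence $e^{-rm}y(a_{-m}x_i)$ tends to $0$ as $m+i\to\infty$, provided $r$ is large. Lift it to a double sequence with the same property. Then \eqref{stab} gives $B_y(\varphi,x_i)\to0$.

The relations \eqref{balanced} for $G$ and for $L$ are immediate, since $L$ commutes with $a_m$. For $Y\in\ov{\fk n}$, the sequence $(\Ad(a_{-m})Y)v_m$ is moderate, and it is flat because $y$ takes $\ov{\fk n}$-invariant values. So $B_y(\varphi*Y,x)=0$ by \eqref{kill}. Thus $B_y$ satisfies \eqref{balanced}.

\smallskip
\textbf{Step 3: the two constructions are inverse.}
For $y=y_A$ we may take $v_m=A(\chi\otimes a_{-m}x)$. Then
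\[
\varphi a_mv_m=\int_N\chi(n)\,A[\varphi*\delta_{a_mna_{-m}},x]\,dn\longrightarrow A[\varphi,x]
\]
by dominated convergence. So $B_{y_A}$ corresponds to $A$.

It remains to see that $B_y=0$ implies $y=0$. If $B_y=0$, then $\varphi a_mv_m=O(e^{-\infty m})$ for all $\varphi$. Lemma \ref{weak} gives $\chi a_mv_m\to0$. But $\chi$ acts as the identity on $\pi/J_N\pi$, so each $\chi a_mv_m$ is a lift of $y(x)$. Since $J_N\pi$ is closed, $y(x)=0$. This completes the proof.\qed

\end{document}
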